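\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H^3}
\newcommand{\hC}{\widehat{\mathbb C}}
\newcommand{\PSL}{\mathrm{PSL}_2}
\newcommand{\SX}{\mathcal X}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Lipschitz classification of Kleinian limit sets]{Invariance of Patterson--Sullivan measures and the Lipschitz classification of Kleinian limit sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

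\begin{abstract}
We classify the limit sets of geometrically finite Kleinian groups up to bi-Lipschitz maps, without assuming any equivariance. We show that box counting recovers the Patterson--Sullivan measure up to a bounded factor, even when cusps make the Hausdorff and packing measures degenerate. We deduce that Lipschitz equivalent limit sets are M\"obius equivalent, with exactly one exception: the Jordan curves of groups without parabolic elements, which Falconer and Marsh classified by dimension. In particular, a quasi-Fuchsian group which has cusps and is not Fuchsian is determined up to commensurability by the Lipschitz class of its quasicircle.
\end{abstract}
\maketitle

\section{\textbf{Introduction}}

A basic question of fractal geometry is to decide when two sets differ only by a bounded distortion of distances. A bijection $f:X\to Y$ between metric spaces is \emph{$L$-bi-Lipschitz} if
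$$
L^{-1}d(x,y)\le d(f(x),f(y))\le L\,d(x,y)\qquad(x,y\in X).
$$
When such a map exists for some $L$, we call $X$ and $Y$ \emph{Lipschitz equivalent} and write $X\sim Y$. For self-similar sets the question goes back to Cooper and Pignataro \cite{CP} and Falconer and Marsh \cite{FM92}, and it has a large literature, see \cite{DS,RRW,XX}. For self-affine carpets see Rao, Yang and Zhang \cite{RYZ}. In this paper we answer it for the limit sets of geometrically finite Kleinian groups.

We first fix the terminology. A \emph{Kleinian group} is a non-elementary discrete subgroup $\Gamma$ of $\PSL(\C)$. Its limit set $\Lambda(\Gamma)\subset\hC$ carries the chordal metric. The group is \emph{geometrically finite} if it is finitely generated and the unit neighbourhood of the convex hull of $\Lambda(\Gamma)$ in $\HH$ has finite volume modulo $\Gamma$. A \emph{cusp} is a parabolic fixed point, and its \emph{rank}, which is $1$ or $2$, is the rank of the group of parabolic elements fixing it. By a \emph{M\"obius map} we mean a conformal or anticonformal automorphism of $\hC$, and by a \emph{circle} a round circle of $\hC$. Two groups are \emph{commensurable} if, after one of them is conjugated by a M\"obius map, they have a common subgroup of finite index.

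Throughout the paper, $\Gamma$ and $\Delta$ are geometrically finite Kleinian groups, and
$$
E=\Lambda(\Gamma),\qquad F=\Lambda(\Delta),\qquad \delta=\dim_HE .
$$

Three kinds of results bear on the question whether $E\sim F$. First, Falconer and Marsh \cite{FM89} proved that approximately self-similar quasicircles are classified by their Hausdorff dimension. This settles the case where $E$ and $F$ are Jordan curves and there are no cusps; see also Lafont, Schmidt and van Limbeek \cite{LSL}. Second, Bonk, Kleiner and Merenkov \cite{BKM} proved that quasisymmetric maps between sets of zero area whose complementary components are round discs (at least three) are M\"obius. Third, by Sullivan \cite{Su82} and Tukia \cite{Tu}, a map which \emph{conjugates the two groups} and is non-singular for their conformal measures is M\"obius. The quasisymmetric geometry of limit sets is much more flexible, see the recent papers \cite{LMM,HL}. It cannot distinguish a group from its quasiconformal deformations. To our knowledge the Lipschitz classification has remained open, even for the quasicircles of punctured torus groups.

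The usual tool in Lipschitz classification is the Hausdorff measure, and cusps can destroy it. If $E\ne\hC$ and $\Gamma$ has cusps of both ranks, then $E$ has zero Hausdorff measure and infinite packing measure in dimension $\delta$ \cite{Su84}. No change of gauge turns either into the Patterson--Sullivan measure $\mu_E$, see \cite{Si}. Rao, Yang and Zhang \cite{RYZ} met a similar obstacle for Bedford--McMullen carpets. Their idea is to use the measure which governs the number of small boxes meeting a set. Such a measure is Lipschitz invariant up to a constant. They then pass to a map which preserves it exactly, and compare exact values of the measure. We follow this plan.

We show that a compact set $A\subset E$ meets about $\mu_E(A)r^{-\delta}$ boxes of the $r$-mesh as $r\to0$ (Theorem \ref{thm:count}). This gives our first result.

\begin{theorem}\label{thm:equivalent}
Let $E\ne\hC$ and let $f:E\to F$ be $L$-bi-Lipschitz. There is a constant $\zeta$, depending only on $L$ and the two groups, such that
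$$
\zeta^{-1}\mu_E(A)\le\mu_F(f(A))\le\zeta\mu_E(A)
$$
for all Borel sets $A\subset E$.
\end{theorem}

\begin{cor}\label{cor:cusps}
If moreover $\delta\ne1$, then $f$ maps the cusps of $\Gamma$ onto the cusps of $\Delta$ and preserves their ranks.
\end{cor}

For dust-like self-similar sets, and for the carpets of \cite{RYZ} with vacant rows and doubling measure, a bi-Lipschitz map multiplies the measure by a constant on some cylinder \cite{CP,FM92,RYZ}. Here is the counterpart for limit sets. The weights in it are those which appear when $\xi$ and $g(\xi)$ are sent to infinity.

\begin{theorem}\label{thm:measure}
Suppose that $E,F\subset\C$, that $E$ is not a circle, and that $E\sim F$. Then there is $L$ with the following property. For every $\xi\in E$ there are an $L$-bi-Lipschitz map $g:E\to F$ and $c>0$ such that
\begin{equation}\label{eq:preserve}
\int_{g(A)}\frac{d\mu_F(w)}{|w-g(\xi)|^{2\delta}}=c\int_A\frac{d\mu_E(z)}{|z-\xi|^{2\delta}}
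\end{equation}
for all Borel sets $A\subset E$.
\end{theorem}

In \cite{RYZ} the exact values are rational, and they are compared through $p$-adic valuations. Ours depend on a continuous parameter $\xi$, and we compare them by differentiating \eqref{eq:preserve} in $\xi$. This is possible because there are sets $A$ whose image $g(A)$ does not change when $g$ is perturbed. The outcome is the main result of the paper.

\begin{theorem}\label{thm:main}
Let $E$ and $F$ be the limit sets of geometrically finite Kleinian groups $\Gamma$ and $\Delta$. Then $E\sim F$ if and only if one of the following holds:
\begin{itemize}
\item[(i)] $E=F=\hC$, or $E$ and $F$ are both circles;
\item[(ii)] $E$ and $F$ are Jordan curves of the same Hausdorff dimension, and neither group has a cusp;
\item[(iii)] $\Gamma$ and $\Delta$ are commensurable.
\end{itemize}
\end{theorem}

A \emph{rough isometry} is a map which changes distances by a bounded additive error and has coarsely dense image. Lafont, Schmidt and van Limbeek \cite{LSL} used the theorem of Falconer and Marsh to construct rough isometries between non-isometric spaces. Among convex hulls of our limit sets there are no further examples.

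\begin{cor}\label{cor:hull}
If the convex hulls of $E$ and $F$ in $\HH$ are roughly isometric, then they are isometric, or {\rm(ii)} holds.
\end{cor}

\begin{remark}
By Bishop and Jones \cite{BJ}, a finitely generated Kleinian group whose limit set has dimension less than $2$ is geometrically finite. So Theorem \ref{thm:main} covers all such groups. We do not treat geometrically infinite groups.
\end{remark}

\begin{example}
The limit sets of quasi-Fuchsian groups of a closed surface are classified by their dimension. Now take a once-punctured torus instead. The limit sets are still quasicircles. By Theorem \ref{thm:main} and Lemma \ref{lem:stabilizer}, each Lipschitz class other than that of the circle is a countable subset of quasi-Fuchsian space. The dimension is a non-constant continuous function on this connected four-dimensional manifold, so its intermediate level sets are uncountable. Hence uncountably many of these quasicircles have the same dimension and are pairwise inequivalent.
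\end{example}

Section \ref{sec:count} contains the box counting estimate, from which Theorem \ref{thm:equivalent} and Corollary \ref{cor:cusps} are derived in Section \ref{sec:invariance}. Theorem \ref{thm:measure} occupies Section \ref{sec:preserve}. In Section \ref{sec:pinned} we find sets whose images are stable under perturbation, and in Section \ref{sec:rigid} we use them to produce a M\"obius map. Section \ref{sec:proof} completes the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:hull}.

\section{\textbf{Box counting on limit sets}}\label{sec:count}

Until Section \ref{sec:proof} we assume that $E,F\ne\hC$. After conjugation, $E$ and $F$ are compact subsets of $\C$, and we use the Euclidean metric on them. Passing to subgroups of finite index, we assume that the groups are torsion free. We write $X\lesssim Y$ if $X\le CY$ for a constant $C$, and $X\asymp Y$ if $X\lesssim Y\lesssim X$.

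Identify $\HH$ with $\C\times(0,\infty)$ and put $o=(0,1)$. Let $P$ be the countable set of cusps of $\Gamma$, and let $k(p)$ be the rank of $p\in P$. We recall five known facts.

\smallskip
\textbf{(K1)} (\cite{Su84}) We have $\delta<2$, and $\delta>k(p)/2$ for all $p\in P$. The \emph{Patterson--Sullivan measure} $\mu_E$ is the unique probability measure on $E$ such that
$$
\mu_E(\gamma A)=\int_A|\gamma'|^\delta\,d\mu_E\qquad(\gamma\in\Gamma).
$$
It has full support and no atoms, and $\Gamma$ acts ergodically on $(E\times E,\mu_E\times\mu_E)$.

\smallskip
\textbf{(K2)} (\cite{Bo}) There is a $\Gamma$-invariant family of disjoint open horoballs $H_p$, $p\in P$, forming finitely many orbits, with the following property. Let the \emph{depth} $\rho(x)$ of $x\in\HH$ be its distance to the complement of $\bigcup H_p$. Then any set of points of bounded depth, at bounded distance from the convex hull of $E$, is bounded modulo $\Gamma$.

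Let $\lambda_p$ be the Euclidean diameter of $H_p$. Disjointness means that
\begin{equation}\label{eq:disjoint}
|p-q|^2\ge\lambda_p\lambda_q\qquad(p\ne q).
\end{equation}
So the $\lambda_p$ are bounded, and after shrinking the horoballs we have $\lambda_p\le1$. For $(\xi,r)\in H_p$,
\begin{equation}\label{eq:depth}
\rho(\xi,r)=\log\frac{\lambda_pr}{|\xi-p|^2+r^2}>0 .
\end{equation}

\textbf{(K3)} (\cite{Bo}) The stabilizer of a cusp $p$ acts cocompactly on $E\setminus\{p\}$. Hence the map $T_p(z)=\lambda_p/(z-p)$, which sends $H_p$ to $\C\times(1,\infty)$, sends $E\setminus\{p\}$ to a set at bounded Hausdorff distance from a line if $k(p)=1$, and from $\C$ if $k(p)=2$.

The bound is uniform in $p$, because there are finitely many orbits of cusps. The line may be taken through $0$, because $T_p(E)$ contains a point of modulus at most $2/\diam E$.

\smallskip
\textbf{(K4)} (The global measure formula \cite{Su84,SV}) Put $\theta(x)=(k(p)-\delta)\rho(x)$ for $x\in H_p$, and $\theta(x)=0$ outside the horoballs. Then
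$$
\mu_E(B(\xi,r))\asymp r^\delta e^{\theta(\xi,r)}\qquad(\xi\in E,\ 0<r\le1).
$$
The function $\theta$ is Lipschitz on $\HH$. In particular $\mu_E$ is doubling.

\smallskip
\textbf{(K5)} (\cite{BJ,AM}) If $E$ is connected, then it is locally connected, and either $\delta>1$ or $E$ is a circle.

\smallskip
At a point which is not a cusp, the limit set can be magnified by the group.

\begin{lemma}\label{lem:zoom}
Let $\xi\in E\setminus P$. There are $r_n\to0$ and $\gamma_n\in\Gamma$ such that $\rho(\xi,r_n)=0$ and the maps $(\gamma_n-\xi)/r_n$ converge in $\PSL(\C)$.

If $E$ does not lie in a circle, then the limits of $(z-\xi)/|z-\xi|$, as $z\to\xi$ in $E$, span $\C$ over $\R$. Consequently no non-empty open subset of $E$ lies in a smooth curve.
\end{lemma}

\begin{proof}
The vertical ray ending at $\xi$ does not eventually stay in one horoball, which gives the $r_n$. By (K2) we can choose $\gamma_n$ so that the points $\gamma_n^{-1}(\xi,r_n)$ are bounded in $\HH$. The maps $(\gamma_n-\xi)/r_n$ send these points to $o$, so a subsequence converges to some $T$.

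If $z\in E$ and $T(z)\ne0,\infty$, then $\gamma_n(z)$ tends to $\xi$ from the direction of $T(z)$. These directions span $\C$ unless $T(E)$ lies in a circle. The last assertion follows, since $E$ is perfect and $P$ is countable.
\end{proof}

Let $N_r(A)$ be the number of squares of the $r$-mesh which meet $A$. The next theorem plays the role of the count of boxes in a cylinder in \cite[Section 2]{RYZ}. It sharpens the theorem of Stratmann and Urba\'nski \cite{SU} that $E$ has box dimension $\delta$.

\begin{theorem}\label{thm:count}
There is a constant $C$ such that every compact set $A\subset E$ satisfies
$$
C^{-1}\mu_E(A)\le\liminf_{r\to0}r^\delta N_r(A)\le\limsup_{r\to0}r^\delta N_r(A)\le C\mu_E(A).
$$
\end{theorem}

\begin{proof}
All constants below are independent of $A$ and $r$. By (K1) there is $\kappa>0$ with $\delta-k(p)/2\ge\kappa$ for all $p\in P$. Fix $r<1/2$. For a cusp with $\lambda_p>r$ put
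$$
E_p=E\cap B\big(p,\sqrt{\lambda_pr}\big).
$$
By \eqref{eq:depth}, if $\xi\in E$ and $(\xi,r)\in H_p$, then $\lambda_p>r$, $\xi\in E_p$ and $\rho(\xi,r)\le\log(\lambda_p/r)$. For $j\ge0$ let
$$
P_j=\{p\in P:\ 2^jr<\lambda_p\le2^{j+1}r,\ E_p\cap A\ne\emptyset\},
$$
and let $m_j(r)$ be the $\mu_E$-measure of the $2^{j+2}r$-neighbourhood of $A$. Then $m_j(r)\le1$, and $m_j(r)\to\mu_E(A)$ as $r\to0$ for each $j$.

We make three estimates for $p\in P_j$. First, the discs $B(p,2^{j-1}r)$ are disjoint by \eqref{eq:disjoint}, and they lie in the above neighbourhood of $A$. Since $\rho(p,2^{j-1}r)\le\log4$, each has measure $\asymp(2^jr)^\delta$. Hence
\begin{equation}\label{eq:number}
\#P_j\lesssim(2^jr)^{-\delta}m_j(r).
\end{equation}
Second,
\begin{equation}\label{eq:boxes}
N_r(E_p)\lesssim(\lambda_p/r)^{k(p)/2}\lesssim2^{j(\delta-\kappa)}.
\end{equation}
This is clear if $k(p)=2$. If $k(p)=1$, then by (K3) there is a line through $p$ whose distance to any $\xi\in E$ is $\lesssim|\xi-p|^2/\lambda_p$. So $E_p$ lies within distance $\lesssim r$ of a segment of length $2\sqrt{\lambda_pr}$, and \eqref{eq:boxes} follows. Third, (K4) at the point $(p,\sqrt{\lambda_pr})$ gives
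\begin{equation}\label{eq:mass}
\mu_E(E_p)\asymp\lambda_p^\delta\,(r/\lambda_p)^{\delta-k(p)/2}\lesssim(2^jr)^\delta2^{-j\kappa}.
\end{equation}

For the upper bound, note that a point $\xi\in A$ outside all the $E_p$ has $\mu_E(B(\xi,r))\asymp r^\delta$. So these points meet $\lesssim r^{-\delta}m_0(r)$ squares. With \eqref{eq:number} and \eqref{eq:boxes} we get
$$
r^\delta N_r(A)\lesssim\sum_{j\ge0}2^{-j\kappa}m_j(r),
$$
and dominated convergence gives the upper bound.

For the lower bound, let $A_J(r)$ be obtained from $A$ by removing all $E_p$ with $p\in P_j$, $j\ge J$. By \eqref{eq:number} and \eqref{eq:mass},
$$
\limsup_{r\to0}\mu_E(A\setminus A_J(r))\lesssim\lim_{r\to0}\sum_{j\ge J}2^{-j\kappa}m_j(r)\lesssim2^{-J\kappa}\mu_E(A).
$$
Thus we can fix $J$, independently of $A$, so that $\liminf_{r\to0}\mu_E(A_J(r))\ge\mu_E(A)/2$. Every $\xi\in A_J(r)$ has $\rho(\xi,r)\le J\log2$, and hence $\mu_E(B(\xi,2r))\lesssim r^\delta$. Therefore $\mu_E(A_J(r))\lesssim r^\delta N_r(A)$, which gives the lower bound.
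\end{proof}

\section{\textbf{Invariance of the measure and of the cusps}}\label{sec:invariance}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:equivalent}}]
The sets $E$ and $F$ have the same dimension $\delta$. For $A\subset E$ we have $N_r(f(A))\asymp N_r(A)$, with constants depending only on $L$. Theorem \ref{thm:count}, applied to both groups, gives the assertion for compact $A$. It extends to Borel sets by inner regularity.
\end{proof}

Corollary \ref{cor:cusps} follows by applying the next lemma to $f$ and $f^{-1}$. We use the letters $\lambda,k,\theta$ for both groups.

\begin{lemma}\label{lem:cusps}
Suppose that $\delta\ne1$. For each cusp $p$ of $\Gamma$ and each $L$ there is a finite set of cusps of $\Delta$, all of rank $k(p)$, which contains $f(p)$ for every $L$-bi-Lipschitz map $f:E\to F$.
\end{lemma}

\begin{proof}
Theorem \ref{thm:equivalent} and the doubling property give $\mu_F(B(f(p),r))\asymp\mu_E(B(p,r))$. By (K4),
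\begin{equation}\label{eq:theta}
\theta(f(p),r)=(k(p)-\delta)\log(\lambda_p/r)+O(1)\qquad(r<\lambda_p),
\end{equation}
uniformly in $f$. Here $k(p)\ne\delta$, since $\delta\ne1$ and $\delta<2$. So there is $r_0>0$, independent of $f$, such that $\theta(f(p),r)\ne0$ for $r<r_0$. The segment $\{f(p)\}\times(0,r_0)$ then lies in a single horoball. Hence $f(p)$ is a cusp with $\lambda_{f(p)}\ge r_0$. There are finitely many such cusps by \eqref{eq:disjoint}. Letting $r\to0$ in \eqref{eq:theta} shows that $k(f(p))=k(p)$.
\end{proof}

\section{\textbf{Measure preserving maps}}\label{sec:preserve}

In this section $E\sim F$ and $E$ is not a circle. By (K5), $F$ is not a circle either. We first show that the magnifications of a bi-Lipschitz map do not escape into the cusps.

\begin{lemma}\label{lem:return}
Let $f:E\to F$ be bi-Lipschitz. There is $L$ such that for every $\gamma\in\Gamma$ there is $\sigma\in\Delta$ for which $\sigma f\gamma$ is $L$-bi-Lipschitz.
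\end{lemma}

\begin{proof}
It suffices to show that every sequence $\gamma_n$ in $\Gamma$ has a subsequence along which $\sigma_nf\gamma_n$ is uniformly bi-Lipschitz for suitable $\sigma_n\in\Delta$. In this proof we use the chordal metric $d$.

Fix distinct $z_1,z_2,z_3\in E$. Choose $M_n\in\PSL(\C)$ so that $f_n=M_nf\gamma_n$ sends them to $0,1,\infty$. We claim that the $f_n$ are uniformly bi-Lipschitz. Put $D(x,y)=d(f_nx,f_ny)/d(x,y)$. The maps $f_n$ distort absolute cross-ratios no more than $f$ does, so
$$
D(x,y)D(z,w)\asymp D(x,z)D(y,w)
$$
for distinct points, uniformly in $n$. As $D(z_i,z_j)\asymp1$, the three numbers $D(x,z_i)$ are comparable. One of them is $\asymp1$, because $x$ is close to at most one $z_i$ and $f_nx$ is close to at most one $f_nz_i$. Hence $D(x,y)\asymp D(x,z_1)D(y,z_2)\asymp1$ for $x,y\notin\{z_1,z_2,z_3\}$. The claim follows by continuity.

The point $x_n=M_n^{-1}(o)$ lies in the convex hull of $F$. Suppose that its depth $\rho_n$ tends to infinity along a subsequence, with $x_n\in H_{p_n}$. Then $T_{p_n}(x_n)=(w_n,e^{\rho_n})$ for some $w_n$, and $S_n=e^{-\rho_n}(T_{p_n}-w_n)$ sends $x_n$ to $o$. By (K3), the set $S_n(F)\setminus\{\infty\}$ is at Euclidean Hausdorff distance $O(e^{-\rho_n})$ from a line or from $\C$. In the first case the distance from $0$ to the line tends to zero, since $o$ is in the convex hull of $S_n(F)$. The maps $M_nS_n^{-1}$ fix $o$, so they lie in a compact group. Thus a subsequence of the sets $f_n(E)=M_n(F)$ converges to a circle or to $\hC$. By the Arzel\`a--Ascoli theorem, $E$ is Lipschitz equivalent to the limit. This contradicts (K5) or (K1).

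So the depths are bounded. By (K2) there are $\sigma_n\in\Delta$ for which $\sigma_n(x_n)$ is bounded. Then $\sigma_nM_n^{-1}$ is bounded in $\PSL(\C)$, and $\sigma_nf\gamma_n=\sigma_nM_n^{-1}f_n$ is uniformly bi-Lipschitz.
\end{proof}

We return to the Euclidean metric. For a bi-Lipschitz map $g:E\to F$, Theorem \ref{thm:equivalent} provides a Jacobian $J_g$ with $\mu_F(g(A))=\int_AJ_g\,d\mu_E$. For $\xi\in E$ put
$$
D_g(z,\xi)=\frac{|g(z)-g(\xi)|}{|z-\xi|},\qquad q_{g,\xi}(z)=\frac{J_g(z)}{D_g(z,\xi)^{2\delta}} .
$$
Then $q_{g,\xi}\asymp1$ almost everywhere, uniformly over $L$-bi-Lipschitz maps. Equation \eqref{eq:preserve} says that $q_{g,\xi}=c$ almost everywhere.

Each $\gamma\in\Gamma$ has $J_\gamma=|\gamma'|^\delta$ and $D_\gamma(z,\xi)^2=|\gamma'(z)||\gamma'(\xi)|$, so $q_{\gamma,\xi}$ is constant. The same is true for elements of $\Delta$. The chain rule gives
\begin{equation}\label{eq:chain}
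q_{\sigma g\gamma,\,\gamma^{-1}\xi}=\mathrm{const}\cdot q_{g,\xi}\circ\gamma\qquad(\gamma\in\Gamma,\ \sigma\in\Delta).
\end{equation}

\begin{lemma}\label{lem:closed}
Let $g_n:E\to F$ be $L$-bi-Lipschitz maps converging uniformly to $g$, and let $\xi_n\to\xi$ in $E$. If $q_{g_n,\xi_n}$ tends in $\mu_E$-measure to a constant $c$, then $q_{g,\xi}=c$ almost everywhere.
\end{lemma}

\begin{proof}
For every continuous function $\varphi$ on $F$, bounded convergence gives
$$
\int\varphi\,d\mu_F=\int(\varphi\circ g_n)\,q_{g_n,\xi_n}D_{g_n}(\cdot,\xi_n)^{2\delta}\,d\mu_E\longrightarrow c\int(\varphi\circ g)\,D_g(\cdot,\xi)^{2\delta}\,d\mu_E .
$$
Hence $J_g=cD_g(\cdot,\xi)^{2\delta}$.
\end{proof}

Let $\SX_L$ be the set of pairs $(g,\xi)$ such that $g:E\to F$ is $L$-bi-Lipschitz and $q_{g,\xi}$ is almost everywhere constant. With the uniform metric on maps, $\SX_L$ is compact by Lemma \ref{lem:closed} and the Arzel\`a--Ascoli theorem. To find a point in it we magnify at a density point, a device familiar from \cite{DS,LM}.

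\begin{proof}[\textbf{Proof of Theorem \ref{thm:measure}}]
Let $f:E\to F$ be bi-Lipschitz, fix $z_0\in E$, and put $q=q_{f,z_0}$. As $\mu_E$ has no atoms, $q$ has a Lebesgue point $x\notin P\cup\{z_0\}$ with respect to $\mu_E$. Take $r_n$ and $\gamma_n$ from Lemma \ref{lem:zoom} at $x$, and let $T=\lim(\gamma_n-x)/r_n$. Since $(z_0-x)/r_n\to\infty$, the points $\xi_n=\gamma_n^{-1}(z_0)\in E$ tend to $\xi=T^{-1}(\infty)$.

Let $K\subset E\setminus\{\xi\}$ be compact. For large $n$ we have $|\gamma_n'|\asymp r_n$ on $K$, and $\gamma_n(K)\subset B(x,Rr_n)$ with $R$ depending only on $K$. Also $\mu_E(B(x,Rr_n))\lesssim r_n^\delta$, because $\rho(x,r_n)=0$. Therefore
$$
\int_K|q\circ\gamma_n-q(x)|\,d\mu_E\lesssim r_n^{-\delta}\int_{B(x,Rr_n)}|q-q(x)|\,d\mu_E\longrightarrow0 .
$$
So $q\circ\gamma_n\to q(x)$ in measure on $E$.

By Lemma \ref{lem:return} we can choose $\sigma_n\in\Delta$ so that the maps $g_n=\sigma_nf\gamma_n$ are uniformly bi-Lipschitz. By \eqref{eq:chain}, $q_{g_n,\xi_n}=c_n\,q\circ\gamma_n$, and necessarily $c_n\asymp1$. Along a subsequence, $c_n$ converges and $g_n$ converges to a map $g$. By Lemma \ref{lem:closed}, $q_{g,\xi}$ is constant.

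Let $L$ be given by Lemma \ref{lem:return} for $g$. By \eqref{eq:chain}, the image of the projection $\SX_L\to E$ contains the orbit $\Gamma\xi$. This orbit is dense and the image is compact, so the projection is onto.
\end{proof}

\section{\textbf{Pinned subsets of limit sets}}\label{sec:pinned}

\begin{defi}
A closed set $A\subsetneq E$ with non-empty interior in $E$ is \emph{pinned} if the following holds: whenever $h_n:E\to E$ are uniformly bi-Lipschitz and converge uniformly to the identity, we have $h_n(A)=A$ for all large $n$.
\end{defi}

The image of a pinned set under a bi-Lipschitz map $E\to F$, or under an element of $\Gamma$, is pinned. The pairs of fixed points of loxodromic elements are dense in $E\times E$. So $\Gamma$ can move any proper closed subset of $E$ into any non-empty open subset. Thus, \emph{if $E$ has one pinned set, then every non-empty open subset of $E$ contains one}.

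We need two facts on a locally connected continuum $X$, see \cite[Chapters IV and V]{Wh}. If $X$ contains no Jordan curve, then it is a dendrite and has cut points. Every Jordan curve in $X$ lies in a \emph{true cyclic element} $Q$; this is a subcontinuum with no cut point of its own, such that each component of $X\setminus Q$ has exactly one boundary point in $X$. A \emph{cut pair} is a pair of points whose removal disconnects the space.

\begin{prop}\label{prop:pinned}
The limit set $E$ has a pinned subset in each of the following cases:
\begin{itemize}
\item[(a)] $E$ is a Jordan curve but not a circle, and $\Gamma$ has a cusp;
\item[(b)] $E$ is connected and has a cut point;
\item[(c)] $E$ is connected, has a cut pair but no cut point, and is not a Jordan curve;
\item[(d)] $E$ is disconnected.
\end{itemize}
\end{prop}

\begin{proof}
Let $h=h_n$ with $n$ large. Boundaries are taken in $E$. By the symmetry between $h$ and $h^{-1}$, one inclusion between $A$ and $h(A)$ is enough.

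(a) Here $\delta>1$ by (K5). Let $A$ be an arc of $E$ joining two cusps. By Lemma \ref{lem:cusps} with $F=E$, each of these cusps has finitely many possible images, so $h$ fixes both. Then $h(A)$ is one of the two arcs joining them, and it must be $A$.

(b) If $E$ were a dendrite, then $\hC\setminus E$ would be connected and simply connected. By Greenberg \cite{Gr}, this is impossible for a geometrically finite group. So $E$ has a true cyclic element $Q$, and $Q\ne E$ because $E$ has a cut point. Let $V$ be a component of $E\setminus Q$, let $v\in Q$ be its boundary point, and put $A=V\cup\{v\}$.

The set $h(V)$ is open and connected, with boundary $\{h(v)\}$. If $v\in h(V)$, then the connected set $Q\setminus\{h(v)\}$ lies in $h(V)$, and hence $Q\subset h(A)$. This is impossible when $h$ is close to the identity, since $Q\not\subset A$. So $h(V)$ avoids $\partial V$. It meets $V$, and therefore $h(V)\subset V$ and $h(A)\subset A$.

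(c) Let $\{x,y\}$ be a cut pair, $V$ a component of $E\setminus\{x,y\}$, and $X=\overline V\ne E$. A continuum cannot fail to be locally connected at only finitely many points, so $X$ is locally connected. Having no cut point, $E$ contains a Jordan curve. This curve is a proper subset of $E$, so $\Gamma$ moves it into $V$. Hence $X$ has a true cyclic element $A$.

A component of $X\setminus A$ containing neither $x$ nor $y$ would be open in $E$ with a single boundary point, which would be a cut point of $E$. So $X\setminus A$ has at most two components, and $\partial A$ is finite.

Choose $0<\varepsilon<\frac12\diam A$ so that the closed discs of radius $2\varepsilon$ about the points of $\partial A$ are disjoint. The set $K=A\setminus\bigcup_{v\in\partial A}B(v,\varepsilon)$ is a compact subset of the interior of $A$. So for large $n$ we have $K\subset h(A)$, and $h$ moves points by less than $\varepsilon$. Then $A\setminus h(A)$ is the union of the sets
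$$
O_v=(A\setminus h(A))\cap B(v,\varepsilon),\qquad v\in\partial A,
$$
which are open in $A$. A point of $\overline{O_v}\setminus O_v$ lies in $\partial h(A)=h(\partial A)$, so it equals $h(v)$. Thus $O_v$ is open and closed in the connected set $A\setminus\{h(v)\}$. It is too small to be the whole of that set, so it is empty. Hence $A\subset h(A)$.

(d) Any proper non-empty open and closed subset of $E$ is pinned.
\end{proof}

\section{\textbf{Rigidity of limit sets with a pinned subset}}\label{sec:rigid}

\begin{theorem}\label{thm:rigid}
Suppose that $E\sim F$, and that $E$ has a pinned subset and is not a circle. Then a M\"obius map sends $E$ onto $F$.
\end{theorem}

We keep these assumptions in this section, and write $I_\xi(z)=1/(z-\xi)$. Let $\SX=\SX_L$, with $L$ as in Theorem \ref{thm:measure}. We compare two nearby points of $\SX$ and keep the leading term of their difference, in the spirit of Ratner's work on horocycle flows \cite{Ra}.

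We use the following remark. If $a\ne0$ is tangent at $\xi$ to a circle $S$, then $I_\xi(S\setminus\{\xi\})$ is a line with direction $1/a$. Hence
\begin{equation}\label{eq:coordinate}
u\mapsto\re(au)\ \text{ is an affine coordinate on the line }I_\xi(S\setminus\{\xi\}).
\end{equation}

\begin{lemma}\label{lem:linear}
Let $(g_n,\xi_n)\to(g,\xi)$ in $\SX$, where $\xi_n\ne\xi$ and $(\xi_n-\xi)/|\xi_n-\xi|\to a$. Put $\eta=g(\xi)$. Then there are $b\in\C$ and $\tau\in\R$ such that
$$
\re\big(aI_\xi(z)\big)=\re\big(bI_\eta(g(z))\big)+\tau\qquad(z\in E\setminus\{\xi\}).
$$
\end{lemma}

\begin{proof}
Put $\eta_n=g_n(\xi_n)$ and $t_n=|\xi_n-\xi|+|\eta_n-\eta|$. Along a subsequence,
$$
(\xi_n-\xi)/t_n\to a_0,\qquad(\eta_n-\eta)/t_n\to b_0,\qquad|a_0|+|b_0|=1 .
$$
Let $c_n$ and $c$ be the constants in \eqref{eq:preserve} for $(g_n,\xi_n)$ and $(g,\xi)$. Let $A$ be a pinned set not containing $\xi$. Applying the definition to $h_n=g^{-1}g_n$, we get $g_n(A)=g(A)$ for large $n$. Hence
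$$
\frac{\int_A|z-\xi_n|^{-2\delta}d\mu_E}{\int_A|z-\xi|^{-2\delta}d\mu_E}
=\frac c{c_n}\cdot\frac{\int_{g(A)}|w-\eta_n|^{-2\delta}d\mu_F}{\int_{g(A)}|w-\eta|^{-2\delta}d\mu_F}.
$$
Uniformly on $A$,
$$
|z-\xi_n|^{-2\delta}=|z-\xi|^{-2\delta}\big(1+2\delta t_n\re(a_0I_\xi(z))+o(t_n)\big),
$$
and there is a similar expansion on $g(A)$. Take logarithms and divide by $2\delta t_n$. We find that $\tau_0=\lim(2\delta t_n)^{-1}\log(c/c_n)$ exists, and that
$$
\big\langle\re(a_0I_\xi)\big\rangle_A=\big\langle\re(b_0I_\eta)\big\rangle_{g(A)}+\tau_0 .
$$
Here the brackets denote averages with respect to $|z-\xi|^{-2\delta}d\mu_E$ and $|w-\eta|^{-2\delta}d\mu_F$. The number $\tau_0$ does not depend on $A$. Every neighbourhood of a point $z\ne\xi$ contains a pinned set, so by continuity
\begin{equation}\label{eq:relation}
\re\big(a_0I_\xi(z)\big)=\re\big(b_0I_\eta(g(z))\big)+\tau_0\qquad(z\in E\setminus\{\xi\}).
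\end{equation}

Suppose that $a_0=0$. Then $b_0\ne0$ and $\re(b_0I_\eta)$ is constant on $F\setminus\{\eta\}$, so $F$ lies in a circle. The vector $b_0$ is tangent to this circle at $\eta$, because $\eta_n\in F$. This contradicts \eqref{eq:coordinate}. Hence $a_0\ne0$ and $a_0=|a_0|a$. It remains to divide \eqref{eq:relation} by $|a_0|$.
\end{proof}

To get several such relations for the same map, we use a case of Fort's theorem \cite{Fo}.

\begin{lemma}\label{lem:lift}
There is $(g,\xi)\in\SX$ with $\xi\notin P$ such that every sequence $\xi_n\to\xi$ in $E$ lifts to a sequence $(g_n,\xi_n)\to(g,\xi)$ in $\SX$.
\end{lemma}

\begin{proof}
The projection $\pi:\SX\to E$ is onto by Theorem \ref{thm:measure}. For each $m$, cover $\SX$ by finitely many compact sets $K_{m,i}$ of diameter at most $1/m$. The boundaries in $E$ of the closed sets $\pi(K_{m,i})$ are nowhere dense. By Baire's theorem, some $\xi\in E\setminus P$ lies on none of them. Take any $(g,\xi)\in\SX$. For each $m$ it belongs to some $K_{m,i}$, and then $\pi(K_{m,i})$ is a neighbourhood of $\xi$. So the distance from $(g,\xi)$ to the fibre $\pi^{-1}(\xi_n)$ tends to zero.
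\end{proof}

The two lemmas will produce a real affine map. The next lemma shows that such a map is a similarity. The idea of testing an affine map against inversions is due to Schwartz \cite{Sc}, who used it for non-uniform lattices.

\begin{lemma}\label{lem:conformal}
Suppose that $E$ does not lie in a circle. Let $g:E\to F$ be bi-Lipschitz and $\xi\in E$. Assume that
$$
I_{g(\xi)}(g(z))=M(I_\xi(z))+v\qquad(z\in E\setminus\{\xi\}),
$$
where $M:\C\to\C$ is $\R$-linear and invertible and $v\in\C$. Then $M$ is a similarity.
\end{lemma}

\begin{proof}
Choose $\gamma_n\in\Gamma$ so that the points $\xi_n=\gamma_n^{-1}\xi$ are distinct. By Lemma \ref{lem:return}, choose $\sigma_n\in\Delta$ so that the maps $g_n=\sigma_ng\gamma_n$ are uniformly bi-Lipschitz. Put $\eta_n=g_n(\xi_n)$. The maps $I_\xi\gamma_nI_{\xi_n}^{-1}$ and $I_{\eta_n}\sigma_nI_{g(\xi)}^{-1}$ fix $\infty$, so they are similarities. Therefore
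\begin{equation}\label{eq:affine}
I_{\eta_n}(g_n(z))=M_n(I_{\xi_n}(z))+v_n,
\end{equation}
where $M_n$ has the same ratio of singular values as $M$.

Pass to a subsequence with $g_n\to g_*$, $\xi_n\to\xi_*$ and $\xi_n\ne\xi_*$. Then $\eta_n\to\eta_*=g_*(\xi_*)$. Evaluating \eqref{eq:affine} at two points of $E\setminus\{\xi_*\}$ shows that $M_n$, $M_n^{-1}$ and $v_n$ are bounded. So we may assume that $M_n\to M_*$ and $v_n\to v_*$, and \eqref{eq:affine} holds for the limits. It suffices to prove that $M_*$ is a similarity.

Let $t_n>0$ be the norm of $(\xi_n-\xi_*,\ \eta_n-\eta_*,\ M_n-M_*,\ v_n-v_*)$. Along a subsequence, this vector divided by $t_n$ converges to some $(a,b,N,w)\ne0$. Put
$$
\Phi_n=I_{\eta_n}\circ g_n,\qquad\Psi_n=I_{\eta_n}\circ g_* .
$$
Write $u=I_{\xi_*}(z)$, so that $I_{\xi_n}(z)=u+t_nau^2+o(t_n)$. Expanding $\Phi_n$ by \eqref{eq:affine} and $\Psi_n$ directly, we obtain
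$$
\frac{\Phi_n(z)-\Psi_n(z)}{t_n}\longrightarrow V(u):=M_*(au^2)+N(u)+w-b\,(M_*(u)+v_*)^2
$$
uniformly on compact subsets of $E\setminus\{\xi_*\}$.

Let $A$ be a pinned set not containing $\xi_*$, and let $\ell:\C\to\R$ be linear. For large $n$ we have $g_n(A)=g_*(A)$, so $\ell\circ\Phi_n$ and $\ell\circ\Psi_n$ have the same maximum on $A$. Their difference is therefore $\ge0$ at some point of $A$ and $\le0$ at some point of $A$. The same follows for $\ell\circ V\circ I_{\xi_*}$. Since there are pinned sets in every open set, $V$ vanishes on $I_{\xi_*}(E\setminus\{\xi_*\})$.

The real and imaginary parts of $V$ are polynomials of degree at most two in $\re u$ and $\im u$. By the last assertion of Lemma \ref{lem:zoom}, they vanish identically. The quadratic terms give
$$
M_*(au^2)=b\,M_*(u)^2\qquad(u\in\C).
$$
If $b=0$, then $a=0$, and $V\equiv0$ forces $N=0$ and $w=0$, which is excluded. So $b\ne0$. Taking $u=1$ and $u=i$ gives $M_*(i)^2=-M_*(1)^2$. Thus $M_*(i)=\pm iM_*(1)$, and $M_*$ is a similarity.
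\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:rigid}}]
The assumptions are symmetric in $E$ and $F$. So we may suppose that either both sets lie in circles, or $E$ does not. Take $(g,\xi)$ from Lemma \ref{lem:lift}. Put $\eta=g(\xi)$ and
$$
Z=I_\xi(E\setminus\{\xi\}),\qquad W=I_\eta(F\setminus\{\eta\}),\qquad G=I_\eta\circ g\circ I_\xi^{-1}:Z\to W .
$$
It suffices to show that $G$ extends to a similarity of $\C$. By Lemma \ref{lem:linear}, for each limit direction $a$ of $E$ at $\xi$, the function $\re(aG^{-1})$ is the restriction to $W$ of a real affine function.

If both sets lie in circles, then $Z$ and $W$ lie in lines. By \eqref{eq:coordinate}, $G^{-1}$ is the restriction of a non-constant affine map between these lines. Such a map extends to a similarity.

If $E$ does not lie in a circle, then Lemma \ref{lem:zoom} provides two independent directions $a$. So $G^{-1}$ extends to a real affine map of $\C$. This map is invertible because $Z$ does not lie in a line. By Lemma \ref{lem:conformal} it is a similarity.
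\end{proof}

\section{\textbf{Proof of Theorem \ref{thm:main}}}\label{sec:proof}

The following lemma is well known, compare \cite{SS}. We include the short proof.

\begin{lemma}\label{lem:stabilizer}
If $E$ is neither a circle nor $\hC$, then its stabilizer $H$ in $\PSL(\C)$ is discrete and contains $\Gamma$ with finite index. Hence any two geometrically finite groups with limit set $E$ have a common subgroup of finite index.
\end{lemma}

\begin{proof}
The group $H$ is closed. Suppose that its identity component $H^0$ is non-trivial. A non-trivial connected subgroup of $\PSL(\C)$ fixes exactly one or two points of $\hC$, or fixes exactly one point of $\HH$, or contains a conjugate of $\PSL(\R)$. The first two cases are impossible, because the non-elementary group $\Gamma$ normalizes $H^0$. In the third case $E$, which has empty interior, is a circle. So $H$ is discrete. The unit neighbourhood of the convex hull of $E$ has finite volume modulo $\Gamma$ and positive volume modulo $H$, so the index is finite.
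\end{proof}

Proposition \ref{prop:pinned} leaves out the connected limit sets with no cut points and no cut pairs, such as carpets and the Apollonian gasket. For these we combine Theorem \ref{thm:equivalent} with two known theorems. The first is Thurston's uniformization of acylindrical manifolds, see \cite{Mc}. For its formulation in terms of the limit set see \cite{BO} and \cite{HL}.

\begin{theorem}[Thurston]\label{thm:thurston}
Let $\Gamma$ be torsion free and geometrically finite, with $E\ne\hC$. Suppose that the components of $\hC\setminus E$ are Jordan domains, and that the closures of any two of them share at most one point. Then there is a quasiconformal homeomorphism $\phi$ of $\hC$ such that $\phi\Gamma\phi^{-1}$ is a geometrically finite Kleinian group and the components of $\hC\setminus\phi(E)$ are round discs.
\end{theorem}

A \emph{Schottky set} is the complement in $\hC$ of a union of at least three disjoint open round discs.

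\begin{theorem}[\cite{BKM}]\label{thm:bkm}
A quasisymmetric map from a Schottky set of zero area onto a Schottky set is the restriction of a M\"obius map.
\end{theorem}

\begin{prop}\label{prop:acyl}
Suppose that $E\ne\hC$ is connected and has no cut point and no cut pair. Then every bi-Lipschitz map $f:E\to F$ is the restriction of a M\"obius map.
\end{prop}

\begin{proof}
We keep the normalizations of Section \ref{sec:count}. Since $E$ is a locally connected continuum without cut points, its complementary components are Jordan domains \cite[Chapter VI]{Wh}. Suppose that two of them, $U_1$ and $U_2$, have two common boundary points $x,y$. Crosscuts from $x$ to $y$ in $U_1$ and $U_2$ form a Jordan curve which meets $E$ only at $x$ and $y$. It separates the two arcs of $\partial U_1\setminus\{x,y\}$, so $\{x,y\}$ is a cut pair, a contradiction.

Thus Theorem \ref{thm:thurston} applies to $\Gamma$, and likewise to $\Delta$. Let $\phi$ and $\psi$ be the resulting maps. The sets $\phi(E)$ and $\psi(F)$ have zero area and are not circles, so they are Schottky sets. By Theorem \ref{thm:bkm}, $\psi f\phi^{-1}$ is the restriction of a M\"obius map $m$. Now Lemma \ref{lem:stabilizer} applies to the groups $m\phi\Gamma\phi^{-1}m^{-1}$ and $\psi\Delta\psi^{-1}$. It gives a subgroup $\Gamma_0$ of finite index in $\Gamma$ such that $f\gamma f^{-1}$ agrees on $F$ with an element of $\Delta$ for each $\gamma\in\Gamma_0$.

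We finish with Sullivan's argument \cite{Su82}, which Theorem \ref{thm:equivalent} makes available. By the chain rule, the function
$$
\frac{D_f(x,y)^{2\delta}}{J_f(x)J_f(y)}
$$
on $E\times E$ is $\Gamma_0$-invariant. By (K1) for $\Gamma_0$, it is constant almost everywhere. Hence $f$ preserves the absolute cross-ratio of almost every quadruple, and by continuity of every quadruple. So for $\xi\in E$ the map $I_{f(\xi)}\circ f\circ I_\xi^{-1}$ multiplies all distances by one constant, and it extends to a similarity of $\C$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
In cases (i) and (iii) a M\"obius map sends $E$ onto $F$, so $E\sim F$. In case (ii), $E\sim F$ by Falconer and Marsh \cite{FM89}. Indeed, $E$ is then a quasicircle with $\mu_E(B(\xi,r))\asymp r^\delta$. Its parametrization by $\mu_E$ is therefore bi-Lipschitz for the metric $d^{1/\delta}$ on $\R/\mathbb Z$, and the same holds for $F$.

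Conversely, let $E\sim F$. If one of the sets is $\hC$, then so is the other. If one is a circle, then so is the other, by (K5). Assume now that (i) and (ii) both fail. We claim that a M\"obius map sends $E$ onto $F$.

If $E$ is a Jordan curve, then so is $F$, and one of the groups has a cusp. By symmetry we may assume that it is $\Gamma$. The claim then follows from Proposition \ref{prop:pinned}(a) and Theorem \ref{thm:rigid}. If $E$ is not a Jordan curve, then it falls under (b), (c) or (d) of Proposition \ref{prop:pinned}, where Theorem \ref{thm:rigid} applies again, or under Proposition \ref{prop:acyl}. This proves the claim, and Lemma \ref{lem:stabilizer} gives (iii).
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:hull}}]
A rough isometry of the convex hulls induces a bijection $E\to F$ which changes Gromov products $(x\,|\,y)$ by a bounded amount. The chordal distance between $x$ and $y$ is comparable to $e^{-(x|y)}$, so $E\sim F$. Unless (ii) holds, Theorem \ref{thm:main} gives a M\"obius map from $E$ onto $F$. Its extension to $\HH$ is an isometry between the convex hulls.
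\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} J. W. Anderson and B. Maskit, {\it On the local connectivity of limit sets of Kleinian groups}, Complex Variables Theory Appl., \textbf{31} (1996), 177--183.

\bibitem{BO} Y. Benoist and H. Oh, {\it Geodesic planes in geometrically finite acylindrical 3-manifolds}, Ergodic Theory Dynam. Systems, \textbf{42} (2022), 514--553.

\bibitem{BJ} C. J. Bishop and P. W. Jones, {\it Hausdorff dimension and Kleinian groups}, Acta Math., \textbf{179} (1997), 1--39.

\bibitem{BKM} M. Bonk, B. Kleiner and S. Merenkov, {\it Rigidity of Schottky sets}, Amer. J. Math., \textbf{131} (2009), 409--443.

\bibitem{Bo} B. H. Bowditch, {\it Geometrical finiteness for hyperbolic groups}, J. Funct. Anal., \textbf{113} (1993), 245--317.

\bibitem{CP} D. Cooper and T. Pignataro, {\it On the shape of Cantor sets}, J. Differential Geom., \textbf{28} (1988), 203--221.

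\bibitem{DS} G. David and S. Semmes, {\it Fractured fractals and broken dreams}, Oxford Univ. Press, 1997.

\bibitem{FM89} K. J. Falconer and D. T. Marsh, {\it Classification of quasi-circles by Hausdorff dimension}, Nonlinearity, \textbf{2} (1989), 489--493.

\bibitem{FM92} K. J. Falconer and D. T. Marsh, {\it On the Lipschitz equivalence of Cantor sets}, Mathematika, \textbf{39} (1992), 223--233.

\bibitem{Fo} M. K. Fort, Jr., {\it Points of continuity of semi-continuous functions}, Publ. Math. Debrecen, \textbf{2} (1951), 100--102.

\bibitem{Gr} L. Greenberg, {\it Fundamental polyhedra for Kleinian groups}, Ann. of Math., \textbf{84} (1966), 433--441.

\bibitem{HL} P. Ha\"issinsky and Y. Luo, {\it Quasisymmetric universality, quasi-isometric classification and topological rigidity of Kleinian groups}, arXiv:2608.12287.

\bibitem{LSL} J.-F. Lafont, B. Schmidt and W. van Limbeek, {\it Quasicircle boundaries and exotic almost-isometries}, Ann. Inst. Fourier, \textbf{67} (2017), 863--877.

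\bibitem{LM} M. Llorente and P. Mattila, {\it Lipschitz equivalence of subsets of self-conformal sets}, Nonlinearity, \textbf{23} (2010), 875--882.

\bibitem{LMM} Y. Luo, M. Mj and S. Mukherjee, {\it Universality of the Basilica}, arXiv:2601.13553.

\bibitem{Mc} C. McMullen, {\it Iteration on Teichm\"uller space}, Invent. Math., \textbf{99} (1990), 425--454.

\bibitem{RRW} H. Rao, H. J. Ruan and Y. Wang, {\it Lipschitz equivalence of Cantor sets and algebraic properties of contraction ratios}, Trans. Amer. Math. Soc., \textbf{364} (2012), 1109--1126.

\bibitem{RYZ} H. Rao, Y. M. Yang and Y. Zhang, {\it Invariance of multifractal spectrum of uniform self-affine measures and its applications}, arXiv preprint, first posted May 2020.

\bibitem{Ra} M. Ratner, {\it Rigidity of horocycle flows}, Ann. of Math., \textbf{115} (1982), 597--614.

\bibitem{Sc} R. E. Schwartz, {\it The quasi-isometry classification of rank one lattices}, Publ. Math. IH\'ES, \textbf{82} (1995), 133--168.

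\bibitem{Si} D. Simmons, {\it On interpreting Patterson--Sullivan measures of geometrically finite groups as Hausdorff and packing measures}, Ergodic Theory Dynam. Systems, \textbf{36} (2016), 2675--2686.

\bibitem{SU} B. Stratmann and M. Urba\'nski, {\it The box-counting dimension for geometrically finite Kleinian groups}, Fund. Math., \textbf{149} (1996), 83--93.

\bibitem{SV} B. Stratmann and S. L. Velani, {\it The Patterson measure for geometrically finite groups with parabolic elements, new and old}, Proc. London Math. Soc., \textbf{71} (1995), 197--220.

\bibitem{Su82} D. Sullivan, {\it Discrete conformal groups and measurable dynamics}, Bull. Amer. Math. Soc., \textbf{6} (1982), 57--73.

\bibitem{Su84} D. Sullivan, {\it Entropy, Hausdorff measures old and new, and limit sets of geometrically finite Kleinian groups}, Acta Math., \textbf{153} (1984), 259--277.

\bibitem{SS} P. Susskind and G. A. Swarup, {\it Limit sets of geometrically finite hyperbolic groups}, Amer. J. Math., \textbf{114} (1992), 233--250.

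\bibitem{Tu} P. Tukia, {\it A rigidity theorem for M\"obius groups}, Invent. Math., \textbf{97} (1989), 405--431.

\bibitem{Wh} G. T. Whyburn, {\it Analytic topology}, Amer. Math. Soc. Colloq. Publ., vol.~28, 1942.

\bibitem{XX} L. F. Xi and Y. Xiong, {\it Algebraic criteria for Lipschitz equivalence of dust-like self-similar sets}, J. Lond. Math. Soc., \textbf{103} (2021), 760--780.

\end{thebibliography}
\end{document}
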